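\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\O{\mathcal O}
\def\M{\mathcal M}
\def\LL{\mathcal L}
\def\a{\mathfrak a}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Homogenization in arbitrary open sets]{Homogenization of the Dirichlet problem in arbitrary open sets: The exact order of the error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\O\subset\R^d$, $d\ge2$, be a bounded open set with no assumptions on the boundary. We consider the operator $A_{D,\eps}=-\dv g(x/\eps)\nabla$ in $\O$ with the Dirichlet condition, where $g$ is a real symmetric measurable periodic matrix. We determine the order of the worst-case error made when $A_{D,\eps}^{-1}$ is replaced by the inverse of the effective operator in the $L_2$-operator norm. It is the squared $L_2$-modulus of continuity of the gradients of the effective solutions, extended by zero. The upper estimate is two-parametric, with a constant independent of $\O$. The lower estimate is attained on a finite family of explicit laminates. For simply connected planar domains, the critical exponent of the convergence rate is the root $\gamma_*$ of the equation $B(-\gamma)=1-\gamma$, where $B$ is the universal integral means spectrum of conformal maps. We have $0.71<\gamma_*<0.99$. In particular, the estimate $O(\eps)$ fails in a quasidisc.
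\end{abstract}
\maketitle

\section*{Introduction}

This paper is about convergence rates in periodic homogenization when the boundary is irregular. For the general theory we refer to \cite{BeLP,ZhKO}.

\subsection{Statement of the problem}
Let $g$ be a $\mathbb Z^d$-periodic real symmetric matrix-valued function, bounded and uniformly positive, and let $g^0$ be its effective matrix. In a bounded open set $\O\subset\R^d$, let $A_{D,\eps}$ and $A_D^0$ be the Dirichlet realizations of $-\dv g(x/\eps)\nabla$ and $-\dv g^0\nabla$. Whatever the set $\O$, the quantity
\begin{equation}\label{err}
\|A_{D,\eps}^{-1}-(A_D^0)^{-1}\|_{L_2(\O)\to L_2(\O)}
\end{equation}
tends to zero with $\eps$. We ask which property of $\O$ determines its order, and how large it can be if $\O$ is only known to be a simply connected planar domain.

\subsection{A survey of known error estimates}
In $\R^d$, operator estimates of order $\eps$ go back to M.~Sh.~Birman and T.~A.~Suslina \cite{BSu}. An approach based on the Steklov smoothing was developed by V.~V.~Zhikov and S.~E.~Pastukhova \cite{ZhPas}. In domains of class $C^{1,1}$, the quantity \eqref{err} is $O(\eps)$. This was shown by G.~Griso \cite{Gr} for scalar equations, and in \cite{KLS,PSu,Su} for systems. For such domains, Yu.~M.~Meshkova and T.~A.~Suslina \cite{MSu} treated systems with lower order terms and bounded the difference of the resolvents at a point $\zeta$ by $C(\arg\zeta)\eps|\zeta|^{-1/2}$.

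For Lipschitz domains, C.~E.~Kenig, F.~Lin, and Z.~Shen \cite{KLS} and Q.~Xu \cite{Xu} obtained the order $\eps$ up to logarithmic factors. N.~N.~Senik \cite{Se} derives rates from an assumed Sobolev regularity of the effective problem, again in domains with a Lipschitz structure. For rougher boundaries, estimates with a small unspecified power of $\eps$ serve as a tool in large-scale regularity theory; see, e.g., \cite{Zhu}. We know of no earlier result that identifies the order of \eqref{err} beyond the Lipschitz class, or that bounds it from below in terms of the boundary.

A related question is the decay of solutions near a rough boundary, which E.~B.~Davies \cite{Da} estimated through the constant in the Hardy inequality. In the simply connected planar case, his method gives the decay that corresponds to the exponent $\gamma=1/2$ below.

\subsection{Main results}
Extend $u=(A_D^0)^{-1}f$ by zero to $\R^d$. Up to constant factors, our basic quantity is
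\[
\M(\eps)\asymp\sup_{\|f\|_{L_2(\O)}=1}\ \sup_{|h|\le\eps}\ \int_{\R^d}|\nabla u(x+h)-\nabla u(x)|^2\,dx .
\]
For every bounded open set $\O$ and $0<\eps\le1$, we prove that
\begin{equation}\label{intro1}
c\,\M(\eps)\le\sup_g\|A_{D,\eps}^{-1}-(A_D^0)^{-1}\|_{L_2(\O)\to L_2(\O)}\le C_\O\,\M(\eps).
\end{equation}
The supremum is over the matrices $g$ with a given effective matrix $g^0$ and a given, sufficiently large, ellipticity constant. For the lower bound, $2d(d+1)$ laminates independent of $\O$ and $\eps$ suffice. So the rate $O(\eps^s)$ is equivalent to a Besov regularity property of the effective problem (Theorem~\ref{T3}).

Next, let $B(t)$ be the universal integral means spectrum of bounded univalent functions, and let $\gamma_*$ solve $B(-\gamma)=1-\gamma$. If $\gamma<\gamma_*$, then in every bounded simply connected planar domain
\begin{equation}\label{intro2}
\|(A_{D,\eps}-\zeta I)^{-1}-(A_D^0-\zeta I)^{-1}\|_{L_2(\O)\to L_2(\O)}\le C(\arg\zeta)\,\eps^\gamma|\zeta|^{\gamma/2-1},
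\end{equation}
with a constant independent of the domain. If $\gamma>\gamma_*$, then \eqref{err} is not $O(\eps^\gamma)$ for some such domain and some $g$ (Theorem~\ref{T4}). For general open sets the convergence can be arbitrarily slow.

Our proofs use the maximum principle and do not cover systems. We do not decide the case $\gamma=\gamma_*$, and the numerical value of $\gamma_*$ remains a question about conformal maps.

\subsection{Method}
The scheme is that of \cite{MSu}, which in turn builds on \cite{PSu,Su}. One extends the effective solution to $\R^d$, forms the first order approximation with the Steklov smoothing, and removes its boundary values by a boundary layer term. Duality then bounds the error in $L_2$ by the square of the error in energy, and a resolvent identity moves the spectral parameter.

In \cite{MSu}, the regularity of $\partial\O$ enters through an extension operator, a cut-off function near $\partial\O$, and the $H^2$-estimate. We replace all three. The solution $u$ is extended by zero. For $f\ge0$, the cut-off function is $1-u/U$, where $U>0$ is a smoothing of $u$; this makes the corrector multiplicative. The remaining boundary term is estimated using the fact that the extended $u$ is a subsolution.

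The lower bound is a quantitative form of the complementary energy argument behind the Reuss bound; cf.\ \cite{ZhKO}. In the planar case we use two classical devices of the theory of integral means, root transforms and lacunary series; cf.\ \cite{CJ,Ma,Po}.

\subsection{Plan of the paper}
Section~\ref{S1} deals with $\R^d$. The main theorems are stated in Section~\ref{S2}, and Section~\ref{S3} contains two lemmas on nonnegative solutions. The upper and lower estimates are proved in Sections~\ref{S4} and~\ref{S5}. Planar domains are the subject of Section~\ref{S6}. Examples and applications are collected in Section~\ref{S7}.

\subsection{Notation}
Functions are real-valued unless complex numbers appear explicitly. Functions given in $\O$ are extended by zero, and $H^1_0(\O)$ is the closure of $C_0^\infty(\O)$ in $H^1(\R^d)$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and the norm in $L_2(\R^d)$; the latter symbol also denotes the $L_2$-operator norm. The unitary Fourier transform of $u$ is $\widehat u$. We put $\Omega=(-\frac12,\frac12)^d$ and $h^\eps(x)=h(x/\eps)$, and sum over repeated indices. Unless stated otherwise, the constants $c$, $C$ and those implied by $O(\cdot)$ in proofs depend only on $d$ and on $\kappa$ from \eqref{ell}.

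\section{The first order approximation in $\R^d$}\label{S1}

\subsection{The effective matrix}
Let $d\ge2$, and let $g$ be measurable, $\mathbb Z^d$-periodic, real, and symmetric, with
\begin{equation}\label{ell}
\kappa^{-1}\mathbf 1\le g(x)\le\kappa\mathbf 1 .
\end{equation}
Let $\Lambda=(\Lambda_1,\dots,\Lambda_d)$ consist of the periodic solutions with zero mean of $\dv g(e_j+\nabla\Lambda_j)=0$. The effective matrix is defined by $g^0e_j=\int_\Omega g(e_j+\nabla\Lambda_j)\,dx$. It is symmetric and satisfies \eqref{ell}. On $H^1(\R^d)$ we put
\[
\a_\eps[u,v]=(g^\eps\nabla u,\nabla v),\qquad \a^0[u,v]=(g^0\nabla u,\nabla v),
\]
and write $\a_\eps[u]$, $\a^0[u]$ for the quadratic forms. The following facts are known; see \cite[Section~2]{LS} for $1^\circ$ and $2^\circ$, and \cite[Corollary~2.4]{PSu} for $3^\circ$.

\begin{proposition}\label{P1}
$1^\circ$. We have $\|\Lambda\|_{L_\infty}\le C$.

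$2^\circ$. There are periodic functions $\sigma_{ikj}=-\sigma_{kij}\in H^1_{\rm loc}$ with $\|\sigma_{ikj}\|_{L_\infty}\le C$ such that
$\bigl(g(e_j+\nabla\Lambda_j)-g^0e_j\bigr)_i=\partial_k\sigma_{ikj}$.

$3^\circ$. For $w\in H^1(\R^d)$ we have $\|(\nabla\Lambda)^\eps w\|\le C(\|w\|+\eps\|\nabla w\|)$.
\end{proposition}

\subsection{Smoothing}
For $u\in H^1(\R^d)$, put
\begin{equation}\label{E}
E_\eps[u]:=\int_{\R^d}\frac{\eps^2|\xi|^4}{1+\eps^2|\xi|^2}\,|\widehat u(\xi)|^2\,d\xi .
\end{equation}
This functional increases with $\eps$ and does not exceed $\|\nabla u\|^2$. By the Plancherel theorem and averaging over $h$, it is comparable with $\sup_{|h|\le\eps}\|\nabla u(\cdot+h)-\nabla u\|^2$.

Let $S_\eps u(x)=\int_\Omega u(x-\eps y)\,dy$ be the Steklov smoothing. Let $\Theta_\eps$ be the convolution with $\eps^{-d}\rho(x/\eps)$, where $\rho(x)=c\exp(-\sqrt{1+|x|^2})$ and $\int\rho=1$. We put
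\begin{equation}\label{UZY}
U=S_\eps\Theta_\eps u,\qquad Z=\eps\Lambda^\eps\cdot\nabla U,\qquad Y=U+Z .
\end{equation}

\begin{lemma}\label{L1}
Let $u\in H^1(\R^d)$ and $E=E_\eps[u]$. If $V=U$ or $V=S_\eps u$, then
\[
\|\nabla(u-V)\|^2+\eps^{-2}\|u-V\|^2\le CE,\qquad cE\le\a^0[u,u-V]\le CE .
\]
Moreover, $\eps^2\|\nabla^2U\|^2\le\eps^2\|\nabla^2\Theta_\eps u\|^2\le CE$.
\end{lemma}

\begin{proof}
In both cases $\widehat V(\xi)=m(\eps\xi)\widehat u(\xi)$, where $m$ is the characteristic function of an even probability density with finite second moment. Hence $1-m(\xi)$ is comparable with $|\xi|^2(1+|\xi|^2)^{-1}$. Also, $\widehat\rho$ decays rapidly and $\|S_\eps\|\le1$. All claims now follow from the Plancherel theorem.
\end{proof}

\begin{lemma}\label{L2}
If $h$ is periodic and $h\in L_2(\Omega)$, then
\[
\eps\,|(h^\eps\partial_iU,\partial_k\partial_jU)|\le C\|h\|_{L_2(\Omega)}E_\eps[u].
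\]
\end{lemma}

\begin{proof}
For constant $h$ the left-hand side vanishes, since $\xi_i\xi_k\xi_j$ is odd and $|\widehat U|^2$ is even. So let $h$ have zero mean, and let $G=\partial_iU$. The value $S_\eps(h^\eps G)(x)$ is the mean of $h^\eps G$ over $x+\eps\Omega$, and it does not change if we subtract from $G$ its mean over this cube. The Cauchy and Poincar\'e inequalities on the cube, followed by integration in $x$, give
\[
\|S_\eps(h^\eps G)\|\le C\eps\|h\|_{L_2(\Omega)}\|\nabla G\| .
\]
Since $(h^\eps G,\partial_k\partial_jU)=(S_\eps(h^\eps G),\partial_k\partial_j\Theta_\eps u)$, Lemma~\ref{L1} completes the proof.
\end{proof}

\subsection{The energy of the first order approximation}

\begin{proposition}\label{P2}
Let $u,\eta\in H^1(\R^d)$ and $E=E_\eps[u]$. Then
\begin{align}
|\a_\eps[Y,\eta]-\a^0[u,\eta]|&\le CE^{1/2}\|\nabla\eta\|,\label{res}\\
|\a_\eps[Y]-\a^0[U]|&\le CE.\label{en}
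\end{align}
\end{proposition}

\begin{proof}
We have $\nabla Y=(e_j+\nabla\Lambda_j)^\eps\partial_jU+\eps\Lambda_j^\eps\nabla\partial_jU$. By Proposition~\ref{P1},
\[
(g^\eps\nabla Y)_i=(g^0\nabla U)_i+\eps\,\partial_k(\sigma_{ikj}^\eps\partial_jU)+r_i,\qquad
r_i=\eps\,(g_{ik}\Lambda_j-\sigma_{ikj})^\eps\,\partial_k\partial_jU .
\]
The middle term is divergence free, because $\sigma$ is skew-symmetric. Therefore
\begin{equation}\label{id}
\a_\eps[Y,\eta]=\a^0[U,\eta]+(r,\nabla\eta),
\end{equation}
and \eqref{res} follows from Lemma~\ref{L1}. Now take $\eta=Y$ in \eqref{id}:
\[
\a_\eps[Y]-\a^0[U]=-(\dv g^0\nabla U,Z)+\bigl(r,(e_j+\nabla\Lambda_j)^\eps\partial_jU\bigr)+\eps(r,\Lambda_j^\eps\nabla\partial_jU).
\]
The first two terms are finite sums of the expressions estimated in Lemma~\ref{L2}, with $\|h\|_{L_2(\Omega)}\le C$. The third is at most $C\eps^2\|\nabla^2U\|^2\le CE$ in absolute value.
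\end{proof}

\section{Statement of the problem. Main results}\label{S2}

\subsection{The operators}
Let $\O\subset\R^d$ be a nonempty bounded open set. The restrictions of $\a_\eps$ and $\a^0$ to $H^1_0(\O)$ generate selfadjoint operators $A_{D,\eps}$ and $A_D^0$ in $L_2(\O)$. Let $\lambda_1>0$ be the first eigenvalue of $A_D^0$. For $\lambda\ge0$ and $\eps>0$, put
\begin{gather*}
\M(\eps;\lambda):=\sup_{\|f\|=1}E_\eps\bigl[(A_D^0+\lambda I)^{-1}f\bigr],\qquad \M(\eps):=\M(\eps;0),\\
\mathcal R(\eps;\lambda):=\M(\eps;\lambda)+\eps(\lambda+\lambda_1)^{-1/2}.
\end{gather*}
These quantities depend only on $g^0$ and $\O$. The corrector is the operator
\[
K(\eps;\lambda)=\Lambda^\eps\cdot\nabla S_\eps\Theta_\eps(A_D^0+\lambda I)^{-1}.
\]
For $\zeta=|\zeta|e^{i\phi}$ with $0<\phi<2\pi$, we put $c(\phi)=|\sin\phi|^{-1}$ if $\operatorname{Re}\zeta>0$ and $c(\phi)=1$ otherwise, as in \cite{MSu}.

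\subsection{Arbitrary open sets}

\begin{theorem}\label{T1}
For all $\eps>0$, $\lambda\ge0$, and $\zeta\in\mathbb C\setminus[0,\infty)$ we have
\begin{align}
\|(A_{D,\eps}+\lambda I)^{-1}-(A_D^0+\lambda I)^{-1}\|&\le C\,\mathcal R(\eps;\lambda),\label{T1a}\\
\bigl\|\nabla\bigl((A_{D,\eps}+\lambda I)^{-1}-(A_D^0+\lambda I)^{-1}-\eps K(\eps;\lambda)\bigr)\bigr\|&\le C\,\mathcal R(\eps;\lambda)^{1/2},\label{T1b}\\
\|(A_{D,\eps}-\zeta I)^{-1}-(A_D^0-\zeta I)^{-1}\|&\le C\,c(\phi)^2\,\mathcal R(\eps;|\zeta|).\label{T1c}
\end{align}
The constant $C$ depends only on $d$ and $\kappa$.
\end{theorem}

Now let $g^0$ be any constant symmetric matrix satisfying \eqref{ell}. Let $\mathcal N$ consist of the vectors $e_i$ and $e_i+e_k$, $i<k$. For $l\in\mathcal N$ and $j=0,1,2,3$, define a laminate $g_{l,j}$ by
\begin{equation}\label{lam}
g_{l,j}(x)^{-1}=(g^0)^{-1}+\frac1{4\kappa}\cos\Bigl(2\pi\, l\cdot x+\frac{\pi j}2\Bigr)\,l\otimes l .
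\end{equation}
These $2d(d+1)$ matrices form the family $\mathcal G(g^0)$. They satisfy \eqref{ell} with $2\kappa$ in place of $\kappa$. Each has effective matrix $g^0$, because $g_{l,j}^{-1}g^0e_i-e_i$ is the gradient of a periodic function.

\begin{theorem}\label{T2}
For all $\eps>0$ and $\lambda\ge0$ we have
\[
\max_{g\in\mathcal G(g^0)}\|(A_{D,\eps}+\lambda I)^{-1}-(A_D^0+\lambda I)^{-1}\|\ge c\,\M(\eps;\lambda).
\]
The constant $c>0$ depends only on $d$ and $\kappa$.
\end{theorem}

\begin{theorem}\label{T3}
$1^\circ$. We have $\M(\eps)\to0$ as $\eps\to0$, and $\M(\eps)\ge c_\O\,\eps$ for $0<\eps\le1$. Here $c_\O>0$ depends on $g^0$ and $\O$. Consequently, \eqref{intro1} holds for the class of all $g$ that have effective matrix $g^0$ and satisfy \eqref{ell} with $2\kappa$ in place of $\kappa$.

$2^\circ$. Let $0<s\le1$. The quantity \eqref{err} is $O(\eps^s)$ for every $g$ with effective matrix $g^0$ if and only if, for every $f\in L_2(\O)$, the function $(A_D^0)^{-1}f$ extended by zero belongs to $B^{1+s/2}_{2,\infty}(\R^d)$.
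\end{theorem}

For Lipschitz domains, the regularity in $2^\circ$ with $s=1$ is classical \cite{Sa}. Our interest is in the sets where it fails.

\subsection{Simply connected planar domains}
For a univalent function $\psi$ in the unit disc $\mathbb D$, put
\[
\beta_\psi(t)=\limsup_{r\to1}\frac{\ln\int_0^{2\pi}|\psi'(re^{i\theta})|^t\,d\theta}{|\ln(1-r)|},\qquad
B(t)=\sup\{\beta_\psi(t):\psi\text{ is bounded}\};
\]
see \cite[Chapter~8]{Po}. The function $B$ is finite, convex, and nonnegative, and $B(0)=0$. Hence $B(-\gamma)+\gamma$ is continuous and strictly increasing for $\gamma\ge0$, and there is a unique $\gamma_*\in(0,1]$ with
\begin{equation}\label{gamma}
B(-\gamma_*)=1-\gamma_* .
\end{equation}

\begin{theorem}\label{T4}
Let $d=2$.

$1^\circ$. Let $0<\gamma<\gamma_*$, and let $\O$ be a bounded simply connected domain. Then for all $\eps>0$ and $\zeta\in\mathbb C\setminus[0,\infty)$,
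\begin{align}
\|A_{D,\eps}^{-1}-(A_D^0)^{-1}\|&\le C_\gamma\,\eps^\gamma\lambda_1^{\gamma/2-1},\label{T4a}\\
\|(A_{D,\eps}-\zeta I)^{-1}-(A_D^0-\zeta I)^{-1}\|&\le C_\gamma\,c(\phi)^2\eps^\gamma|\zeta|^{\gamma/2-1}.\label{T4b}
\end{align}
The constant $C_\gamma$ depends only on $\gamma$ and $\kappa$.

$2^\circ$. If $\gamma>\gamma_*$, there are a bounded simply connected domain $\O$ and a matrix $g\in\mathcal G(\mathbf 1)$ such that
\[
\limsup_{\eps\to0}\ \eps^{-\gamma}\|A_{D,\eps}^{-1}-(A_D^0)^{-1}\|=\infty .
\]

$3^\circ$. We have $0.71<\gamma_*<0.99$.
\end{theorem}

\section{Auxiliary statements}\label{S3}

In this section $\lambda\ge0$, $f\in L_2(\O)$, $f\ge0$, $f\ne0$, and $u=(A_D^0+\lambda I)^{-1}f$. By the maximum principle, $u\ge0$. We use the notation \eqref{UZY}. Since $|\partial^\alpha\rho|\le C_\alpha\rho$, we have
\begin{equation}\label{harn}
U>0,\qquad\eps|\nabla U|+\eps^2|\nabla^2U|\le CU\quad\text{in }\R^d .
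\end{equation}

\subsection{The multiplier $Z/U$}

\begin{lemma}\label{L3}
Let $b=Z/U$. Then $|b|\le C$ and
\[
\|\nabla(bw)\|\le C\bigl(\|\nabla w\|+\eps^{-1}\|w\|\bigr),\qquad w\in H^1(\R^d).
\]
Multiplication by $b$ maps $H^1_0(\O)$ into itself.
\end{lemma}

\begin{proof}
By \eqref{harn} and Proposition~\ref{P1}($1^\circ$), we have $|b|\le C$ and $|\nabla b|\le C\eps^{-1}(1+|(\nabla\Lambda)^\eps|)$. The estimate follows from Proposition~\ref{P1}($3^\circ$). For $w\in C_0^\infty(\O)$, the function $bw$ lies in $H^1(\R^d)$ and has compact support in $\O$. The last claim follows by density.
\end{proof}

\subsection{The boundary functional}
Put $F=f-\lambda u=A_D^0u$. By the spectral theorem, $\|F\|\le\|f\|$ and $\lambda\|u\|\le\|f\|$. The functional
\begin{equation}\label{Ldef}
\LL(\eta):=(F,\eta)-\a^0[u,\eta],\qquad\eta\in H^1(\R^d),
\end{equation}
vanishes on $H^1_0(\O)$. In a smooth domain it is the integral of $\eta$ against the inward conormal derivative of $u$.

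\begin{lemma}\label{L4}
If $\eta\in H^1(\R^d)$ and $|\eta|\le U$, then
\[
|\LL(\eta)|\le C\bigl(E_\eps[u]+\eps\|f\|\,E_\eps[u]^{1/2}\bigr).
\]
\end{lemma}

\begin{proof}
We first check that $\LL$ is a positive functional. Let $0\le\eta\in C_0^\infty(\R^d)$ and $\chi_n=\min\{nu,1\}$. Then $\chi_n\eta\in H^1_0(\O)$, so $\LL(\chi_n\eta)=0$. Since $g^0\nabla u\cdot\nabla\chi_n\ge0$, we get
\[
(\chi_ng^0\nabla u,\nabla\eta)\le(F,\chi_n\eta).
\]
Let $n\to\infty$. Almost everywhere on the set $\{u=0\}$ we have $\nabla u=0$ and $F=f\ge0$. Hence $\a^0[u,\eta]\le(F,\eta)$. By density, $\LL(\eta)\ge0$ for all nonnegative $\eta\in H^1(\R^d)$.

If $|\eta|\le U$, it follows that
\[
|\LL(\eta)|\le\LL(U)=\LL(U-u)=(F,U-u)+\a^0[u,u-U].
\]
Now apply Lemma~\ref{L1}.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S4}

We keep the assumptions of Section~\ref{S3} and put
\[
u_\eps=(A_{D,\eps}+\lambda I)^{-1}f,\qquad E=E_\eps[u],\qquad\mathcal D=E+\eps\|f\|\|\nabla u\|,\qquad\mathfrak b_\eps=\a_\eps+\lambda(\cdot,\cdot).
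\]
Since $\a^0[u]\le(f,u)\le(\lambda+\lambda_1)^{-1}\|f\|^2$, we have
\begin{equation}\label{DR}
\mathcal D\le C\,\mathcal R(\eps;\lambda)\|f\|^2 .
\end{equation}

\subsection{The estimate in energy}
Our approximation to $u_\eps$ is
\[
v=(1+b)u=u+Z-\Bigl(1-\frac uU\Bigr)Z .
\]
By Lemma~\ref{L3}, $v\in H^1_0(\O)$. Put $e=v-Y=(1+b)(u-U)$. Lemmas~\ref{L1} and~\ref{L3} give
\begin{equation}\label{e}
\|\nabla e\|+\|\nabla(v-u-Z)\|\le CE^{1/2}.
\end{equation}
Next, $v-u=bu=Z+b(u-U)$. So $\|v-u\|\le C\|u\|$ and $\|v-u\|\le C\eps\|\nabla u\|$. Multiplying these inequalities and using $\lambda\|u\|\le\|f\|$, we find
\begin{equation}\label{vu}
\lambda\|v-u\|^2\le C\mathcal D .
\end{equation}

Let $w=u_\eps-v\in H^1_0(\O)$. The equations for $u_\eps$ and $u$ imply
\[
\mathfrak b_\eps[w]=\a^0[u,w]-\a_\eps[Y,w]-\a_\eps[e,w]+\lambda(u-v,w).
\]
By \eqref{res}, \eqref{e}, and \eqref{vu}, the right-hand side is at most $C\mathcal D^{1/2}\mathfrak b_\eps[w]^{1/2}$. Thus
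\begin{equation}\label{w}
\mathfrak b_\eps[w]\le C\mathcal D .
\end{equation}
Since $Z=\eps K(\eps;\lambda)f$, relations \eqref{DR}, \eqref{e}, and \eqref{w} prove the bound \eqref{T1b} on nonnegative $f$. A general $f$ is the difference of its positive and negative parts $f_\pm$.

\subsection{The duality argument}
We have $(f,u_\eps)=2(f,v)-\mathfrak b_\eps[v]+\mathfrak b_\eps[w]$. Substitute $f=F+\lambda u$ on the right and use $(F,v)=\a^0[u,v]$. Subtracting $(f,u)=\a^0[u]+\lambda\|u\|^2$, we obtain
\begin{equation}\label{dual}
(f,u_\eps-u)=2\a^0[u,v]-\a_\eps[v]-\a^0[u]-\lambda\|v-u\|^2+\mathfrak b_\eps[w].
\end{equation}
The last two terms are $O(\mathcal D)$ by \eqref{vu} and \eqref{w}. From Proposition~\ref{P2} and \eqref{e},
\[
\a_\eps[v]=\a_\eps[Y]+2\a_\eps[Y,e]+\a_\eps[e]=\a^0[U]+2\a^0[u,e]+O(E).
\]
Since $v-e=U+Z$, the sum of the first three terms on the right of \eqref{dual} is
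\[
2\a^0[u,U+Z]-\a^0[U]-\a^0[u]+O(E)=2\a^0[u,Z]-\a^0[u-U]+O(E).
\]
Here $\a^0[u-U]=O(E)$ by Lemma~\ref{L1}, and $\a^0[u,Z]=(F,Z)-\LL(Z)$. We have $|(F,Z)|\le C\eps\|f\|\|\nabla u\|$. As $|Z|\le CU$ and $E^{1/2}\le\|\nabla u\|$, Lemma~\ref{L4} gives $\LL(Z)=O(\mathcal D)$. Therefore
\begin{equation}\label{q}
|(f,u_\eps-u)|\le C\mathcal D,\qquad f\ge0 .
\end{equation}

\subsection{Completion of the proof}
Let $q$ be the quadratic form of the selfadjoint operator in \eqref{T1a}. By the parallelogram law, $q(f)=2q(f_+)+2q(f_-)-q(|f|)$. So \eqref{DR} and \eqref{q} imply \eqref{T1a}.

Finally, let $\lambda=|\zeta|$. As in \cite{MSu}, the operator in \eqref{T1c} is obtained from the operator in \eqref{T1a} by multiplying it by $(A_{D,\eps}+\lambda I)(A_{D,\eps}-\zeta I)^{-1}$ on the left and by $(A_D^0+\lambda I)(A_D^0-\zeta I)^{-1}$ on the right. The norm of each factor is at most
\[
\sup_{t\ge0}\frac{t+|\zeta|}{|t-\zeta|}\le2c(\phi).
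\]
This proves \eqref{T1c}.\qed

\section{Proofs of Theorems~\ref{T2} and~\ref{T3}}\label{S5}

\subsection{Proof of Theorem~\ref{T2}}
Let $f\in L_2(\O)$, $u=(A_D^0+\lambda I)^{-1}f$, and $p_0=g^0\nabla u$. Fix $g=g_{l,j}$, write $(g^\eps)^{-1}=(g^0)^{-1}+Q_{l,j}$, and let $u_\eps^{l,j}=(A_{D,\eps}+\lambda I)^{-1}f$.

Suppose that $p-p_0\in L_2(\R^d;\R^d)$ is divergence free in $\R^d$. Then $(f,\eta)=(p,\nabla\eta)+\lambda(u,\eta)$ for $\eta\in H^1_0(\O)$. Completing the squares, we get
\begin{equation}\label{compl}
(f,u_\eps^{l,j})=\max_{\eta\in H^1_0(\O)}\bigl(2(f,\eta)-\a_\eps[\eta]-\lambda\|\eta\|^2\bigr)\le((g^\eps)^{-1}p,p)+\lambda\|u\|^2 .
\end{equation}
Let $\Pi$ be the orthogonal projection onto divergence free fields in $\R^d$. Take
\[
p=p_0-(2\kappa)^{-1}q_{l,j},\qquad q_{l,j}=\Pi Q_{l,j}p_0 .
\]
We have $((g^\eps)^{-1}p_0,q_{l,j})=(\nabla u+Q_{l,j}p_0,q_{l,j})=\|q_{l,j}\|^2$ and $(g^\eps)^{-1}\le2\kappa\mathbf 1$. So \eqref{compl} yields
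\[
(f,u-u_\eps^{l,j})\ge(2\kappa)^{-1}\|q_{l,j}\|^2-(Q_{l,j}p_0,p_0).
\]
Sum over $j$. By \eqref{lam}, $\sum_jQ_{l,j}=0$, and
\[
\sum_j\|q_{l,j}\|^2=\frac1{8\kappa^2}\bigl\|\Pi\bigl(e^{2\pi i\,l\cdot x/\eps}(l\cdot p_0)\,l\bigr)\bigr\|^2
=\frac1{8\kappa^2}\int_{\R^d}\frac{|l\wedge\xi|^2\,(l\cdot g^0\xi)^2}{|\xi+2\pi l/\eps|^2}\,|\widehat u(\xi)|^2\,d\xi .
\]
The denominator is at most $C\eps^{-2}(1+\eps^2|\xi|^2)$. We claim that
\begin{equation}\label{alg}
\sum_{l\in\mathcal N}|l\wedge\xi|^2(l\cdot g^0\xi)^2\ge c|\xi|^4 .
\end{equation}
For $\xi\ne0$, choose $i$ with $e_i\cdot g^0\xi\ne0$, and any $k\ne i$. One of the vectors $e_k$, $e_i+e_k$ is also not orthogonal to $g^0\xi$. This vector and $e_i$ cannot both be parallel to $\xi$, so the sum is positive. Homogeneity in $\xi$ and compactness in $(\xi/|\xi|,g^0)$ give \eqref{alg}.

Summing over $l$, we arrive at $\sum_{l,j}(f,u-u_\eps^{l,j})\ge cE_\eps[u]$. Take the supremum over $\|f\|=1$.\qed

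\subsection{Proof of Theorem~\ref{T3}}
The operator $(A_D^0)^{-1}:L_2(\O)\to H^1(\R^d)$ is compact, and $E_\eps\to0$ uniformly on compact subsets of $H^1(\R^d)$. Hence $\M(\eps)\to0$.

For the lower bound we use a smoothed Rellich--Pohozaev identity. Let $u\ge0$ be a first eigenfunction of $A_D^0$ with $\|u\|=1$, and let $f=\lambda_1u$, $\lambda=0$. The function $\eta=x\cdot\nabla U$ belongs to the Schwartz class, and $\LL(\eta)$ depends only on its values near $\overline\O$. Cutting $\eta$ off outside a ball and applying \eqref{harn} and Lemma~\ref{L4}, we get
\begin{equation}\label{poh}
|\LL(\eta)|\le C_\O\bigl(\eps^{-1}E_\eps[u]+E_\eps[u]^{1/2}\bigr).
\end{equation}
As $\eps\to0$, we have $(f,\eta)\to\lambda_1(u,x\cdot\nabla u)=-d\lambda_1/2$. Write $\widehat U=m_\eps\widehat u$, where $m_\eps(\xi)=m(\eps\xi)$. Then $\widehat\eta=-(d+\xi\cdot\nabla_\xi)(m_\eps\widehat u)$. Integration by parts and dominated convergence give
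\[
\a^0[u,\eta]=\int_{\R^d}(g^0\xi\cdot\xi)\Bigl(\bigl(1-\tfrac d2\bigr)m_\eps-\tfrac12\,\xi\cdot\nabla m_\eps\Bigr)|\widehat u|^2\,d\xi\ \longrightarrow\ \bigl(1-\tfrac d2\bigr)\lambda_1 .
\]
So $\LL(\eta)\to-\lambda_1$, and \eqref{poh} implies $\liminf_{\eps\to0}\eps^{-1}E_\eps[u]>0$. Since $\M$ is increasing, $\M(\eps)\ge c_\O\eps$ on $(0,1]$. Thus $\mathcal R(\eps;0)\le C_\O\M(\eps)$, and \eqref{intro1} follows from Theorems~\ref{T1} and~\ref{T2}.

The family $\mathcal G(g^0)$ is finite. So, by the same two theorems, the rate $O(\eps^s)$ for every $g$ is equivalent to $\M(\eps)=O(\eps^s)$. By the uniform boundedness principle, this means that $\sup_{0<\eps\le1}\eps^{-s}E_\eps[(A_D^0)^{-1}f]<\infty$ for each $f$. The last condition characterizes the elements of $B^{1+s/2}_{2,\infty}(\R^d)$ in $H^1(\R^d)$.\qed

\section{Proof of Theorem~\ref{T4}: assertions $1^\circ$ and $2^\circ$}\label{S6}

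Let $\O\subset\R^2$ be bounded and simply connected. The substitution $x=(g^0)^{1/2}x'$ turns $A_D^0$ into the Dirichlet Laplacian in another such domain, and changes $\M(\eps;\lambda)$ by a factor controlled by $\kappa$. So in estimating $\M$ we may assume that $g^0=\mathbf 1$. In this section, constants may also depend on the exponents $\gamma$, $\gamma_1$, but not on $\O$. Put
\[
\delta(x)=\operatorname{dist}(x,\R^2\setminus\O),\qquad\O_r=\{x\in\O:\delta(x)<r\},\qquad\|w\|_r=\|w\|_{L_2(\O_r)} .
\]

\subsection{Estimates in the neighborhood of the boundary}
Every circle centered at a point $x_0\in\partial\O$ meets $\R^2\setminus\O$. The Poincar\'e inequality on these circles shows that
\begin{equation}\label{poin}
\|w\|_{L_2(D)}\le Cr\|\nabla w\|_{L_2(D)},\qquad w\in H^1_0(\O),\quad D=\{|x-x_0|<2r\}.
\end{equation}
The discs $D$ centered at a maximal $r$-separated subset of $\partial\O$ cover $\O_r$ with bounded overlap. Hence
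\begin{equation}\label{fried}
\|w\|_r\le Cr\|\nabla w\|,\qquad w\in H^1_0(\O).
\end{equation}
If $u\in H^1_0(\O)$ and $-\Delta u=F\in L_2(\O)$, we also have the Caccioppoli inequality
\begin{equation}\label{cacc}
\|\nabla u\|_s\le C\bigl(r^{-1}\|u\|_{s+r}+r\|F\|\bigr),\qquad r,s>0 .
\end{equation}

\begin{lemma}\label{L5}
Let $u\in H^1_0(\O)$ and $-\Delta u=F\in L_2(\O)$. Then
\begin{equation}\label{strip1}
E_\eps[u]\le C\bigl(\eps^{-2}\|u\|_{4\eps}^2+\eps^2\|F\|^2\bigr).
\end{equation}
If $u\ge0$, then
\begin{equation}\label{strip2}
\eps^{-2}\|u\|_\eps^2\le CE_\eps[u].
\end{equation}
\end{lemma}

\begin{proof}
Let $V=S_\eps u$, and let $\LL$ be given by \eqref{Ldef}. Let $\theta$ be the continuous function of $\delta$ that equals $1$ for $\delta\le\eps$, vanishes for $\delta\ge2\eps$, and is linear in between. Then $(1-\theta)V\in H^1_0(\O)$, so by Lemma~\ref{L1},
\[
cE_\eps[u]\le\a^0[u,u-V]=(F,u-V)+\LL(\theta V).
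\]
The first term on the right is at most $C\eps\|F\|E_\eps[u]^{1/2}$. For the second,
\[
|\LL(\theta V)|\le\|F\|\|u\|_{3\eps}+C\|\nabla u\|_{3\eps}\bigl(\|\nabla u\|_{3\eps}+\eps^{-1}\|u\|_{3\eps}\bigr).
\]
Together with \eqref{cacc}, this gives \eqref{strip1}.

Let $u\ge0$, $u\ne0$. Then \eqref{harn} holds, so $U$ varies by a bounded factor on each disc of radius $2\eps$. Apply \eqref{poin} with $r=\eps$ to $w=u/U\in H^1_0(\O)$, and sum over the covering of $\O_\eps$. We get $\|u\|_\eps\le C\eps\|U\nabla w\|$. Since
\[
U\nabla w=\nabla(u-U)-(u-U)\nabla U/U,
\]
estimate \eqref{strip2} follows from \eqref{harn} and Lemma~\ref{L1}.
\end{proof}

\subsection{Integral means and the Green function}
For a univalent $\psi$ and $\gamma>0$, put
\[
I_\psi(r;\gamma)=\int_0^{2\pi}|\psi'(re^{i\theta})|^{-\gamma}\,d\theta,\qquad J_\gamma(\psi)=\int_0^1(1-r)^{-\gamma}I_\psi(r;\gamma)\,dr .
\]
By subharmonicity, $I_\psi$ increases with $r$. Hence
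\begin{equation}\label{Jbeta}
\beta_\psi(-\gamma)<1-\gamma\ \Longrightarrow\ J_\gamma(\psi)<\infty\ \Longrightarrow\ \beta_\psi(-\gamma)\le1-\gamma .
\end{equation}
We need a bound for $J_\gamma$ that is uniform in $\psi$. Statements of this kind are familiar in the theory of integral means (cf.\ \cite{CJ,Ma}); we include a proof.

\begin{lemma}\label{L6}
If $0<\gamma<\gamma_*$, then $J_\gamma(\psi)\le C|\psi'(0)|^{-\gamma}$ for all univalent $\psi$ in $\mathbb D$.
\end{lemma}

\begin{proof}
Fix $\gamma_1\in(\gamma,\gamma_*)$. Let $X$ be the set of univalent maps $h:\mathbb D\to\mathbb D$ with $h(0)=0$, with the topology of locally uniform convergence. The set $X\cup\{0\}$ is a compact metrizable space, so $X$ is a Baire space. The functional $J_{\gamma_1}$ is finite on $X$ by \eqref{gamma} and \eqref{Jbeta}, and lower semicontinuous by the Fatou lemma. Therefore it is bounded on a neighborhood $\mathcal U$ of some $h_0\in X$. Fix $\vartheta\in(0,1)$ such that $h_0(\vartheta^2\,\cdot)\in\mathcal U$.

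Normalize $\psi$ by $\psi(0)=0$, $\psi'(0)=1$. For $\frac12\le t<1$ and $N\in\mathbb N$, the root transform
\[
k(z)=z\Bigl(\frac{\psi(tz^N)}{tz^N}\Bigr)^{1/N}
\]
is univalent in $\mathbb D$, and $k'(z)=\psi'(tz^N)(z/k(z))^{N-1}$. By the growth theorem, $\frac14\le|\psi(w)/w|\le(1-|w|)^{-2}$. Thus
\[
|k(z)|\le(1-t)^{-2/N},\qquad|k'(z)|\le4|\psi'(tz^N)| .
\]
Moreover, $k(z)\to z$ locally uniformly as $N\to\infty$, uniformly in $\psi$ and $t$. So we can choose $N\le C|\ln(1-t)|$ such that $|k|\le\vartheta^{-1}$ and $h:=h_0(\vartheta^2k)\in\mathcal U$. Then $|h'(z)|\le C|\psi'(tz^N)|$, whence
\[
C\ge J_{\gamma_1}(h)\ge c\int_{t^{1/N}}^1(1-r)^{-\gamma_1}I_\psi(tr^N;\gamma_1)\,dr\ge c\Bigl(\frac{1-t}N\Bigr)^{1-\gamma_1}I_\psi(t^2;\gamma_1).
\]
By the H\"older inequality, for all $0\le r<1$,
\[
I_\psi(r;\gamma)\le C\Bigl(\frac1{1-r}\ln\frac2{1-r}\Bigr)^{(1-\gamma_1)\gamma/\gamma_1}.
\]
Since $\gamma+(1-\gamma_1)\gamma/\gamma_1=\gamma/\gamma_1<1$, the lemma follows.
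\end{proof}

Let $G$ be the Green function of $\O$, and let $\psi:\mathbb D\to\O$ be conformal, with $\psi(0)=a$. Then $2\pi G(\psi(z),a)=-\ln|z|$. By the Koebe theorem, $\delta(\psi(z))$ is comparable with $(1-|z|)|\psi'(z)|$. Changing variables, we get
\begin{equation}\label{GJ}
\int_\O\frac{G(x,a)^2}{\delta(x)^{2+\gamma}}\,dx\asymp\int_0^1\frac{r\ln^2r}{(1-r)^2}\,(1-r)^{-\gamma}I_\psi(r;\gamma)\,dr .
\end{equation}
The first factor under the last integral is bounded on $(0,1)$ and bounded away from zero on $[\frac12,1)$. So the left-hand side is finite exactly when $J_\gamma(\psi)$ is finite. By Lemma~\ref{L6},
\begin{equation}\label{green}
\int_\O G(x,a)^2\delta(x)^{-2-\gamma}\,dx\le C\delta(a)^{-\gamma},\qquad a\in\O,\quad0<\gamma<\gamma_* .
\end{equation}

\subsection{Decay of solutions near the boundary}

\begin{lemma}\label{L7}
Let $0<\gamma<\gamma_*$, $u\in H^1_0(\O)$, and $-\Delta u=F\in L_2(\O)$. Then
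\[
\|u\|_s\le C(s/R)^{1+\gamma/2}\bigl(\|u\|+R^2\|F\|\bigr),\qquad0<s\le R .
\]
\end{lemma}

\begin{proof}
Fix $\gamma_1\in(\gamma,\gamma_*)$ and $r>0$. Choose a smooth function $\theta$ with $|\nabla^j\theta|\le Cr^{-j}$ for $j\le2$, equal to $1$ for $\delta\le r$ and to $0$ for $\delta\ge7r/4$. Let $H$ be the Dirichlet Laplacian in $\O_{2r}$. By \eqref{fried}, $H\ge cr^{-2}$. We have
\[
\theta u=H^{-1}\theta F+H^{-1}F_1,\qquad F_1=-2\nabla\theta\cdot\nabla u-u\Delta\theta .
\]
The first summand has norm at most $Cr^2\|F\|$. The function $F_1$ is supported in $\{\delta\ge r\}$, and by \eqref{cacc},
\begin{equation}\label{F1}
r^2\|F_1\|\le C\bigl(\|u\|_{3r}+r^2\|F\|\bigr).
\end{equation}

For $L\ge1$, write
\[
H^{-1}=\int_0^{Lr^2}e^{-tH}\,dt+H^{-1}e^{-Lr^2H}.
\]
The last operator has norm at most $Cr^2e^{-cL}$. The kernel of the integral is nonnegative. By domain monotonicity, it is majorized both by $G(x,a)$ and by
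\[
\int_0^{Lr^2}(4\pi t)^{-1}e^{-|x-a|^2/(4t)}\,dt .
\]
By the second bound and the Schur test, the part of this kernel with $|x-a|>Lr$ defines an operator of norm at most $Lr^2e^{-L/4}$. Let $T$ be the operator defined by the remaining part. The Cauchy inequality gives
\[
|TF_1(x)|^2\le\pi L^2r^2\int_\O G(x,a)^2F_1(a)^2\,da .
\]
Integrating over $\O_s$ and using \eqref{green} with the exponent $\gamma_1$, we obtain
\[
\|TF_1\|_s\le CL(s/r)^{1+\gamma_1/2}r^2\|F_1\| .
\]

Take $s=r/n$ with $n\ge3$, and let $L$ be a sufficiently large multiple of $\ln n$. Since $\theta=1$ in $\O_s$, the above estimates and \eqref{F1} yield
\[
\|u\|_{r/n}\le C\,n^{-1-\gamma_1/2}\ln n\;\|u\|_{3r}+Cr^2\|F\| ,
\]
with $C$ independent of $n$. Fix $n$ so large that the coefficient of $\|u\|_{3r}$ is at most $(3n)^{-1-\gamma/2}$. Then $\varphi(t)=t^{-1-\gamma/2}\|u\|_t$ satisfies
\[
\varphi\bigl(t/(3n)\bigr)\le\varphi(t)+Ct^{1-\gamma/2}\|F\| .
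\]
Iterating from $t=R$ and summing a geometric series, we get the lemma for $s=R(3n)^{-j}$. Intermediate values of $s$ are covered by the monotonicity of $\|u\|_s$.
\end{proof}

\subsection{Completion of the proof}
Let $0<\gamma<\gamma_*$, $\lambda\ge0$, and $R=(\lambda+\lambda_1)^{-1/2}$. For $u=(A_D^0+\lambda I)^{-1}f$ we have $\|u\|\le R^2\|f\|$ and $\|F\|\le\|f\|$. If $4\eps\le R$, then \eqref{strip1} and Lemma~\ref{L7} give
\[
\mathcal R(\eps;\lambda)\le C\bigl(\eps^\gamma R^{2-\gamma}+\eps^2+\eps R\bigr)\le C\eps^\gamma R^{2-\gamma}.
\]
If $4\eps>R$, the same bound holds for the operator in \eqref{T1a}, because both resolvents have norm at most $CR^2$. So in all cases this operator has norm at most $C\eps^\gamma(\lambda+\lambda_1)^{\gamma/2-1}$. This gives \eqref{T4a}, and \eqref{T4b} follows as in the proof of \eqref{T1c}.

Assertion $2^\circ$ is a consequence of \eqref{gamma} and the next lemma, applied with any $\gamma_1\in(\gamma_*,\gamma)$.

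\begin{lemma}\label{L8}
Let $\psi$ be bounded and univalent, and let $\O=\psi(\mathbb D)$. Suppose that $\beta_\psi(-\gamma_1)>1-\gamma_1$ for some $\gamma_1>0$. Then for each $\gamma>\gamma_1$ there is $g\in\mathcal G(\mathbf 1)$ for which \eqref{err} is not $O(\eps^\gamma)$.
\end{lemma}

\begin{proof}
Otherwise, $\M(\eps)=O(\eps^\gamma)$ by Theorem~\ref{T2}. Let $f\ge0$ be a smooth function with integral $1$, radial about $a=\psi(0)$ and supported in a small disc. Outside this disc, $(A_D^0)^{-1}f=G(\cdot,a)$. By \eqref{strip2}, $\|G(\cdot,a)\|_\eps^2=O(\eps^{2+\gamma})$. Summing over dyadic values of $\eps$, we see that the integral \eqref{GJ} with the exponent $\gamma_1$ is finite. Then $J_{\gamma_1}(\psi)<\infty$, which contradicts \eqref{Jbeta}.
\end{proof}

\section{Applications of the general results}\label{S7}

\subsection{A quasidisc. Proof of Theorem~\ref{T4}($3^\circ$)}
Define $\psi$ by
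\begin{equation}\label{psi}
\psi(0)=0,\qquad\psi'(z)=\exp\Bigl(-\frac15\sum_{k\ge0}z^{2^k}\Bigr).
\end{equation}
Since $\sum_k2^kr^{2^k}\le2r/(1-r)$, we have $(1-|z|^2)|z\psi''/\psi'|\le\frac45$. By Becker's criterion \cite{Be}, a bound less than $1$ for this expression implies that $\psi$ is univalent and extends to a quasiconformal map of the plane. So $\psi(\mathbb D)$ is a bounded quasidisc.

The Taylor coefficients of $(\psi')^{-\gamma/2}$ are not smaller than those of $\prod_k(1+\frac\gamma{10}z^{2^k})$, which are nonnegative. By the Parseval identity and the uniqueness of binary expansions,
\[
I_\psi(r;\gamma)\ge2\pi\prod_{k\ge0}\Bigl(1+\frac{\gamma^2}{100}\,r^{2^{k+1}}\Bigr).
\]
For $r=1-2^{-n}$ we have $r^{2^{k+1}}\ge1-2^{k+1-n}$, so the product is at least a constant times $(1+\gamma^2/100)^n$. Therefore $\beta_\psi(-\gamma)\ge\log_2(1+\gamma^2/100)$. For $\gamma=0.989$ the right-hand side exceeds $0.014$, while $1-\gamma=0.011$. Hence $\gamma_*<0.99$.

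In the other direction, H.~Hedenmalm and S.~Shimorin \cite{HSh} proved that $\beta_\psi(-1)\le0.403$ for all univalent $\psi$. By convexity, $B(-\gamma)\le0.403\,\gamma$ for $0\le\gamma\le1$. Then \eqref{gamma} gives $\gamma_*\ge1/1.403>0.71$.\qed

Lemma~\ref{L8} now yields an explicit example.

\begin{corollary}
Let $\O=\psi(\mathbb D)$ with $\psi$ given by \eqref{psi}. For at least one of the twelve real-analytic matrices in $\mathcal G(\mathbf 1)$, the quantity \eqref{err} is not $O(\eps^{0.99})$.
\end{corollary}

\subsection{Arbitrarily slow convergence}

\begin{proposition}
Let $d\ge2$, and let $h(\eps)>0$ tend to zero with $\eps$. There are a bounded open set $\O\subset\R^d$ and a matrix $g\in\mathcal G(\mathbf 1)$ for which \eqref{err} is not $O(h(\eps))$.
\end{proposition}

\begin{proof}
We indicate the set in the notation $\M_\O$. D.~Cioranescu and F.~Murat \cite{CM} constructed perforated subsets $\O^{(k)}$ of a fixed ball such that the solutions of $-\Delta u_k=1$ in $H^1_0(\O^{(k)})$ converge weakly, but not strongly, in $H^1(\R^d)$. By the Kolmogorov--Riesz compactness criterion, $\sup_kE_\eps[u_k]$ does not tend to zero with $\eps$. By monotonicity in $\eps$, there is $c_0>0$ such that $\sup_k\M_{\O^{(k)}}(\eps)>c_0$ for all $\eps>0$. Also, $\M_{r\O}(r\eps)=r^2\M_\O(\eps)$.

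Take disjoint balls of radii $r_j$ in a bounded region, and choose $\eps_j\to0$ with $h(\eps_j)\le r_j^2/j$. In the $j$th ball, place a rescaled set $\O^{(k_j)}$ for which $\M(\eps_j)\ge cr_j^2$. The union $\O$ of these sets satisfies $\M_\O(\eps_j)\ge c\,j\,h(\eps_j)$. Now apply Theorem~\ref{T2}.
\end{proof}

\subsection{The heat equation and eigenvalues in the plane}

\begin{corollary}
Let $\O\subset\R^2$ be a bounded simply connected domain, and let $0<\gamma<\gamma_*$. Let $\lambda_{\eps,j}$ and $\lambda_j$ be the eigenvalues of $A_{D,\eps}$ and $A_D^0$ in nondecreasing order. Then for $t>0$ and $j\ge1$,
\[
\|e^{-tA_{D,\eps}}-e^{-tA_D^0}\|\le C_\gamma\,\eps^\gamma t^{-\gamma/2},\qquad
|\lambda_{\eps,j}-\lambda_j|\le C_\gamma\,\eps^\gamma\lambda_j^{1+\gamma/2}.
\]
The constant $C_\gamma$ depends only on $\gamma$ and $\kappa$.
\end{corollary}

\begin{proof}
For the first estimate, represent the exponentials by Cauchy integrals over the rays $\arg\zeta=\pm\pi/4$ and use \eqref{T4b}. For the second, apply \eqref{T4b} at $\zeta=-\lambda_j$, the minimax principle, and the inequality $\lambda_{\eps,j}\le\kappa^2\lambda_j$.
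\end{proof}

\end{document}
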